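\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1 \rfloor}
\DeclareMathOperator*{\Av}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\begin{document}

\title[Ergodic averages along generalized polynomials]{Norm convergence of multiple ergodic averages along generalized polynomials}
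\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiple ergodic averages along arbitrary generalized polynomials are shown to converge in $L^2$ whenever the transformations generate a nilpotent group. Convergence holds along every F\o lner sequence in $\bZ^d$ and, for $d=1$, along the primes. The commuting case solves a problem from Frantzikinakis's list. We use a higher order form of the separation argument of Bj\"orklund and Fish for approximate lattices to reduce both results to a convergence theorem for maps which are polynomial only on a window.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Walsh's Theorem and the aim of the paper}

A \emph{generalized polynomial} on $\bZ^d$ is a function built from real polynomials by finitely many additions, multiplications and applications of the integer part $\fl{\cdot}$. Let $T_1,\ldots,T_\ell$ be commuting invertible measure-preserving transformations of a probability space $(X,\mu)$, let $f_1,\ldots,f_\ell \in L^\infty(\mu)$, and write $Tf = f \circ T$. Walsh \cite{Wa} proved that the averages
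\begin{equation}
\label{eq_basic}
\frac1N \sum_{n=1}^N T_1^{u_1(n)} f_1 \cdots T_\ell^{u_\ell(n)} f_\ell
\end{equation}
converge in $L^2(\mu)$ when $u_1,\ldots,u_\ell$ are integer polynomials. For $\ell = 1$, Bergelson and Leibman \cite{BL} had earlier proved convergence for every integer-valued generalized polynomial. We give an affirmative answer to the following question, which is one of the problems in Frantzikinakis's survey \cite{Fr2}.

\begin{question}
Do the averages \eqref{eq_basic} converge in $L^2(\mu)$ for every $\ell$ and all integer-valued generalized polynomials $u_1,\ldots,u_\ell$?
\end{question}

\subsection{Some motivating examples}

\subsubsection{Nested brackets}

For real numbers $\alpha,\beta,\gamma$, consider
\[
\frac1N \sum_{n=1}^N T^{n\fl{\alpha n}} f_1 \cdot T^{\fl{\beta n \fl{\gamma n^2}}} f_2 .
\]
Walsh's argument rests on the fact that repeated differencing annihilates a polynomial. This already fails for $\fl{\alpha n}$ when $\alpha$ is irrational. An outermost bracket can be removed by passing to a suspension flow, because its removal changes the exponent by a bounded amount. An inner bracket cannot be treated in this way: $n\fl{\alpha n}$ differs from $\alpha n^2$ by the unbounded quantity $n\{\alpha n\}$, where $\{\cdot\}$ is the fractional part.

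\subsubsection{Windows}
\label{subsec:window}

Let $J \subset [0,1)$ be an interval of length less than $1/2$, and consider the cut-and-project set $E = \{ n \in \bZ : \{\alpha n\} \in J\}$. If $n$, $n+a$, $n+b$ and $n+a+b$ all lie in $E$, then
\[
\fl{\alpha(n+a+b)} - \fl{\alpha(n+a)} - \fl{\alpha(n+b)} + \fl{\alpha n}
\]
is an integer of absolute value less than $1$, so it is zero. Thus $\fl{\alpha n}$ behaves like a linear function, and $n\fl{\alpha n}$ like a quadratic one, as long as we stay inside $E$.

This is the mechanism behind the Szemer\'edi theorem of Bj\"orklund and Fish \cite{BF}. They thicken a cross-section by a neighbourhood so small that every approximate pattern is forced by separation to be exact \cite[Lemma 2.3]{BF}. They then control the constraint of staying in an approximate lattice by a weight coming from a hull \cite[Proposition 5.3]{BF}. We apply the first step to differences of all orders, and we carry weights from a hull through Walsh's induction.

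\subsection{General framework}

Throughout, $G$ is a nilpotent group of invertible measure-preserving transformations of $(X,\mu)$. We regard its elements as operators on functions, and products in $G$ are products of operators. A \emph{one-parameter subgroup} is a homomorphism $t \mapsto T^t$ from $\bZ$ or from $\bR$ into $G$. No continuity is required. A \emph{generalized polynomial map} $g : \bZ^d \to G$ is a map of the form
\begin{equation}
\label{eq_map}
g(n) = T_1^{u_1(n)} \cdots T_r^{u_r(n)},
\end{equation}
where each $T_j$ is a one-parameter subgroup and $u_j$ is a generalized polynomial with values in the domain of $T_j$.

We write $\Av_{n \in \Phi}$ for the average over a finite set $\Phi$. A sequence $(\Phi_N)$ of non-empty finite subsets of $\bZ^d$ is \emph{F\o lner} if $|\Phi_N \triangle (\Phi_N + m)|/|\Phi_N| \to 0$ for every $m \in \bZ^d$.

\subsection{Main convergence results}

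Our first theorem is proved in Section \ref{sec:main}.

\begin{theorem}
\label{Thm_Main}
Let $g_1,\ldots,g_\ell : \bZ^d \to G$ be generalized polynomial maps and let $f_1,\ldots,f_\ell \in L^\infty(\mu)$. For every F\o lner sequence $(\Phi_N)$ in $\bZ^d$, the averages
\[
\Av_{n \in \Phi_N} \ \prod_{i=1}^\ell g_i(n) f_i
\]
converge in $L^2(\mu)$. The limit does not depend on the F\o lner sequence.
\end{theorem}

Our second theorem is proved in Section \ref{sec:primes}.

\begin{theorem}
\label{Thm_Primes}
In the setting of Theorem \ref{Thm_Main}, let $d = 1$. Then the averages
\[
\Av_{p \leq N, \ p \ \mathrm{prime}} \ \prod_{i=1}^\ell g_i(p) f_i
\]
converge in $L^2(\mu)$.
\end{theorem}

The case $\ell = 1$ gives a mean ergodic theorem which was proved for commuting operators and F\o lner averages in \cite{BL}.

\begin{corollary}
Let $U_1,\ldots,U_r$ be unitary operators which generate a nilpotent group, and let $u_1,\ldots,u_r : \bZ^d \to \bZ$ be generalized polynomials. The averages of $U_1^{u_1(n)} \cdots U_r^{u_r(n)}$ converge strongly along every F\o lner sequence and, if $d=1$, along the primes.
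\end{corollary}

\begin{proof}
We may assume that the Hilbert space is separable, and we regard it as a real space. The Gaussian construction embeds the representation in the Koopman representation of a measure-preserving action of the same group. The two theorems give convergence on bounded functions. Since the averages are contractions, they converge on all of $L^2$.
\end{proof}

\subsection{Solution to a problem on Frantzikinakis's list}

Taking $d=1$, $G$ abelian, $g_i(n) = T_i^{u_i(n)}$ and $\Phi_N = \{1,\ldots,N\}$ in Theorem \ref{Thm_Main} answers the question above. As far as we know, it was open even for $\ell = 2$ and $T_1 = T_2$.

The closest earlier results are the following. For ordinary polynomials, Theorem \ref{Thm_Main} is due to Walsh \cite{Wa} and, for general F\o lner sequences, to Zorin-Kranich \cite{ZK}. Frantzikinakis, Host and Kra \cite{FHK} showed how to transfer polynomial convergence for commuting transformations to the primes. Koutsogiannis \cite{Ko1,Ko2} treated commuting transformations with iterates $\fl{p(n)}$, where $p$ is a real polynomial, along both the integers and the primes. Bergelson, Leibman and Son \cite{BLS} characterized joint ergodicity along generalized \emph{linear} functions. Multiple \emph{recurrence} along a large class of generalized polynomials was proved by McCutcheon \cite{Mc}.

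\subsection{Main dynamical result}

For $E \subset \bZ^d$ and $m \in \bZ^d$, put $E_m = E \cap (E - m)$. For $u : E \to \bR$, define $\Delta_m u : E_m \to \bR$ by $\Delta_m u(n) = u(n+m) - u(n)$. We say that $u$ has \emph{degree at most $r$ on $E$} if
\[
\Delta_{m_0} \cdots \Delta_{m_r} u(n) = 0
\]
whenever all $2^{r+1}$ points $n + \sum_{i \in S} m_i$, $S \subset \{0,\ldots,r\}$, lie in $E$. A bound $r<0$ on the degree means that $u = 0$. A map $g : E \to G$ is \emph{locally polynomial} if it has the form \eqref{eq_map} with functions $u_j$ of finite degree on $E$.

The \emph{hull} $\Omega_w$ of a weight $w : \bZ^d \to [0,1]$ is the closure of its translates under pointwise convergence. We call $w$ \emph{regular} if, for all $\omega_1,\ldots,\omega_s \in \Omega_w$, the averages of the product $\omega_1 \cdots \omega_s$ converge along every F\o lner sequence.

\begin{theorem}[Convergence on a window]
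\label{Thm_Window}
Let $w$ be a regular weight, and let $g_1,\ldots,g_\ell$ be locally polynomial maps from $E = \{ n : w(n) \neq 0\}$ to $G$. For all $f_1,\ldots,f_\ell \in L^\infty(\mu)$ and every F\o lner sequence $(\Phi_N)$, the averages
\[
\Av_{n \in \Phi_N} w(n) \prod_{i=1}^\ell g_i(n) f_i
\]
converge in $L^2(\mu)$. Here the terms with $n \notin E$ are read as zero.
\end{theorem}

\begin{remark}
The reduction of systems and the use of dual functions in the proof are due to Walsh \cite{Wa}. We follow Tao's ultraproduct version of his argument \cite{Ta}; see also \cite{Au}. Our use of filtrations is modelled on \cite{ZK}. The fact that bracket polynomials are locally polynomial on suitable sets is familiar in higher order Fourier analysis, see \cite{To}. The new point is that Walsh's induction can be run inside a window. Each step replaces $w$ by $w \cdot w(\cdot + m)$, which confines the average to exactly the set where the next difference is under control. Compactness of the hull gives the uniformity in $m$ that the induction requires.
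\end{remark}

\subsection{Potential extensions}

We do not identify the limits, and the argument says nothing about almost everywhere convergence. It also does not cover iterates such as $\fl{n^{3/2}}$, whose higher differences are small only when the steps are short compared with $n$.

\subsection{Organization of the paper}

Section \ref{sec:prel} recalls the facts on nilmanifolds that we use and develops the algebra of locally polynomial maps. Section \ref{sec:sep} decomposes $\bZ^d$ into windows on which given generalized polynomials have finite degree. Theorems \ref{Thm_Window}, \ref{Thm_Main} and \ref{Thm_Primes} are proved in Sections \ref{sec:window}, \ref{sec:main} and \ref{sec:primes} respectively.

\section{Preliminaries}
\label{sec:prel}

\subsection{Nilmanifolds}

A \emph{nilsystem} $(Z,\tau)$ is a compact nilmanifold $Z$ together with an action $\tau$ of $\bZ^d$ by translations. We denote the Haar probability measure by $m_Z$. A \emph{nilsequence} is a function $n \mapsto F(\tau(n)z)$ with $F \in C(Z)$ and $z \in Z$. We need the following standard facts, see \cite{Le} and \cite{HK}.

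\begin{itemize}
\item[(N1)] The averages of a nilsequence converge along every F\o lner sequence. If $\tau$ is ergodic, the limit is $\int F \, dm_Z$ for every $z$.
\item[(N2)] If $d=1$, $\tau$ is ergodic and $Z$ has $q$ connected components, then $\tau(qk)$ preserves each component and is ergodic on it, for every $k \geq 1$.
\end{itemize}

The next result is \cite[Theorem A]{BL}. The map $\Theta$ constructed there is piecewise polynomial in Malcev coordinates, and we retain only the resulting continuity.

\begin{theorem}[Bergelson-Leibman]
\label{Thm_BL}
Let $b_1,\ldots,b_k$ be bounded generalized polynomials on $\bZ^d$. There exist an ergodic nilsystem $(Z,\tau)$, a point $z_o \in Z$ and a map $\Theta : Z \to \bR^k$, continuous on an open set of full Haar measure, such that
\[
(b_1(n),\ldots,b_k(n)) = \Theta(\tau(n)z_o), \quad \textrm{for all $n \in \bZ^d$}.
\]
\end{theorem}

\begin{lemma}
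\label{Lemma_regular}
Every nilsequence with values in $[0,1]$ is a regular weight.
\end{lemma}

\begin{proof}
We may take $0 \leq F \leq 1$. The set of sequences $F(\tau(\cdot)z)$, $z \in Z$, is compact and translation invariant, so it contains the hull. A product of $s$ such sequences is a nilsequence on $Z^s$, and (N1) applies.
\end{proof}

\subsection{Locally polynomial maps}
\label{subsec:filtration}

Degree bounds are preserved by sums, restrictions and translations. For $r \geq 0$, a function $u$ has degree at most $r$ on $E$ if and only if every $\Delta_m u$ has degree at most $r-1$ on $E_m$. Moreover, if $u$ and $v$ have degrees at most $r$ and $s$ on $E$, then $uv$ has degree at most $r+s$ on $E$. This follows by induction on $r+s$ from the identity
\[
\Delta_m(uv) = (\Delta_m u) \, v(\cdot + m) + u \, \Delta_m v \quad \textrm{on $E_m$}.
\]

Fix an integer $D \geq 1$. Let $\kappa \geq 1$ bound the nilpotency class of $G$, and set
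\[
L = \kappa(D+1).
\]
The maps $E \to G$ form a group under pointwise multiplication. For $p \geq 1$, an \emph{elementary map of level $p$} is a map $n \mapsto T^{u(n)}$, where $T$ is a one-parameter subgroup and $u$ has degree at most $D+1-p$ on $E$. A \emph{commutator of level $p$} is either an elementary map of level $p$, or a map $[x,y] = x^{-1}y^{-1}xy$, where $x$ and $y$ are commutators whose levels add up to $p$. Let $\cP_p(E)$ be the group generated by the commutators of level at least $p$. Any finite collection of locally polynomial maps on $E$ lies in $\cP_1(E)$ once $D$ is large enough.

\begin{lemma}
\label{Lemma_filtration}
The groups $\cP_1(E) \supset \cP_2(E) \supset \cdots$ have the following properties.
\begin{itemize}
\item[(i)] $[\cP_p(E),\cP_q(E)] \subset \cP_{p+q}(E)$, and $\cP_{L+1}(E)$ is trivial.
\item[(ii)] If $x \in \cP_p(E)$ and $m \in \bZ^d$, then $x$ and $x(\cdot+m)$ restrict to elements of $\cP_p(E_m)$, and $x^{-1} x(\cdot + m) \in \cP_{p+1}(E_m)$.
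\end{itemize}
\end{lemma}

\begin{proof}
If $x$ is a generator of $\cP_p$ and $y$ is elementary, then $y^{-1}xy = x[x,y] \in \cP_p$. The elementary maps are closed under inversion and generate $\cP_1$, so $\cP_p$ is normal in $\cP_1$. The generators of $\cP_p$ commute with those of $\cP_q$ modulo the normal subgroup $\cP_{p+q}$, which gives the inclusion in (i). A non-trivial commutator is built from at most $\kappa$ elementary maps, and each of these has level at most $D+1$. Hence $\cP_{L+1}$ is trivial.

The first assertion in (ii) holds for generators, and hence in general. For the second, we must show that the homomorphisms $x \mapsto x|_{E_m}$ and $x \mapsto x(\cdot+m)|_{E_m}$ agree on $\cP_p(E)$ modulo $\cP_{p+1}(E_m)$. It suffices to check this for commutators of level $p$, for every $p$. For an elementary map $x = T^u$ we have $x^{-1}x(\cdot+m) = T^{\Delta_m u}$, which has level $p+1$. By (i), for $x \in \cP_p$ and $y \in \cP_q$, the class of $[x,y]$ modulo $\cP_{p+q+1}$ depends only on the class of $x$ modulo $\cP_{p+1}$ and that of $y$ modulo $\cP_{q+1}$. The claim follows by induction on the length of the commutator.
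\end{proof}

\subsection{Shapes and reductions}

The bookkeeping in our inductions must not depend on the window or on the shifts. We therefore encode it by words.

A \emph{shape} is a finite set $I \subset \{0,1,2,\ldots\}^L$ of words which contains $o = (0,\ldots,0)$. Let $\lambda(i,k)$ be the length of the longest common prefix of the words $i$ and $k$. A \emph{system of shape $I$ on $E$} is a family $(g_i)_{i \in I}$ in $\cP_1(E)$ such that $g_o = 1$ and
\[
g_i^{-1} g_k \in \cP_{\lambda(i,k)+1}(E), \quad \textrm{for all $i,k \in I$}.
\]
Any maps $g_1,\ldots,g_\ell \in \cP_1(E)$, together with $g_0 = 1$, form a system of shape
\[
I_\ell = \{ (i,0,\ldots,0) : 0 \leq i \leq \ell \}.
\]

Suppose that $I \neq \{o\}$, and let $j$ be the lexicographically largest word in $I$. For $i \in I \setminus \{j\}$, put $t_i = \lambda(i,j)+1$, so that $1 \leq t_i \leq L$. If $t_i = L$, let $i' = i$. Otherwise, let $i'$ be obtained from $i$ by replacing the letter in position $t_i+1$ with a new letter. The new letters are chosen by some fixed rule, so that they are distinct and do not occur in any word of $I$. The \emph{reduced shape} is
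\[
I' = \{ i, i' : i \in I \setminus \{j\} \}.
\]
The words $i$ and $i'$ have the same first $t_i$ letters, and these letters already show that $i < j$. Hence $\max I' < \max I$. The lexicographic order on words of length $L$ is a well-order, so repeated reduction reaches $\{o\}$ after a finite number $c(I)$ of steps.

\begin{lemma}
\label{Lemma_reduction}
Let $(g_i)_{i \in I}$ be a system of shape $I \neq \{o\}$ on $E$, let $j = \max I$ and let $m \in \bZ^d$. For $i \neq j$, define
\[
g_i^{(m)}(n) = g_j(n) \, g_j(n+m)^{-1} g_i(n+m), \quad n \in E_m.
\]
If $i' = i$, then $g_i^{(m)} = g_i$ on $E_m$. Attaching $g_i$ to $i$ and $g_i^{(m)}$ to $i'$ gives a system of shape $I'$ on $E_m$.
\end{lemma}

\begin{proof}
The map $x = g_j^{-1}g_i$ lies in $\cP_{t_i}(E)$. By Lemma \ref{Lemma_filtration},
\begin{equation}
\label{eq_close}
g_i^{-1} g_i^{(m)} = x^{-1} x(\cdot + m) \in \cP_{t_i+1}(E_m).
\end{equation}
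This group is trivial if $t_i = L$, which proves the first assertion.

Now take two distinct words of $I'$, and let $t$ be the length of their common prefix. If one of them is a new word $i'$, then $t \leq t_i$, because its letter in position $t_i+1$ occurs in no other word. Replacing $i'$ with $i$ thus leaves the first $t$ letters unchanged. By \eqref{eq_close}, it also leaves unchanged the left coset of the attached map modulo $\cP_{t+1}(E_m)$. So we are reduced to two words of $I$ with the same first $t$ letters, and their maps lie in the same coset by assumption.
\end{proof}

\section{A separation principle for generalized polynomials}
\label{sec:sep}

The aim of this section is to extend the observation in Subsection \ref{subsec:window} to all generalized polynomials.

\begin{theorem}[Decomposition into windows]
\label{Thm_Decomp}
Let $u_1,\ldots,u_r$ be generalized polynomials on $\bZ^d$. There exist an integer $D \geq 1$, an ergodic nilsystem $(Z,\tau)$ and $z_o \in Z$ with the following property. For every $\eps > 0$, there are continuous functions $F_0,\ldots,F_s : Z \to [0,1]$ such that
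\[
F_0 + \cdots + F_s = 1, \qquad \int F_0 \, dm_Z \leq \eps,
\]
and, for $1 \leq a \leq s$, each of $u_1,\ldots,u_r$ has degree at most $D$ on the set $\{ n : F_a(\tau(n)z_o) \neq 0\}$.
\end{theorem}

We begin with the higher order analogue of \cite[Lemma 2.3]{BF}.

\begin{lemma}
\label{Lemma_sep}
Suppose that $v$ has degree at most $r \geq 0$ on $E$, and that the values of $\{v\}$ on $E$ lie in an interval of length less than $2^{-r}$. Then $\fl{v}$ has degree at most $r$ on $E$.
\end{lemma}

\begin{proof}
Wherever the differences are defined,
\[
\Delta_{m_0} \cdots \Delta_{m_r} \fl{v} = - \Delta_{m_0} \cdots \Delta_{m_r} \{v\}.
\]
The left-hand side is an integer. The right-hand side is a sum of $2^r$ differences of values of $\{v\}$, so its absolute value is less than $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Decomp}]
Fix expressions for $u_1,\ldots,u_r$, and assign a non-negative formal degree to every subexpression. A polynomial has its usual degree, with constants having degree $0$. A sum has the larger of the two degrees, a product has their sum, and $\fl{v}$ has the degree of $v$. Let $D \geq 1$ bound all formal degrees. Let $v_1,\ldots,v_k$ be the subexpressions to which the integer part is applied.

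Suppose that, on some set $E$, each $\{v_i\}$ takes values in an interval of length less than $2^{-D}$. By induction on the expression, using Lemma \ref{Lemma_sep} and the rules for sums and products, the degree on $E$ of each subexpression is at most its formal degree. In particular, each $u_j$ has degree at most $D$ on $E$.

Apply Theorem \ref{Thm_BL} to $\{v_1\},\ldots,\{v_k\}$, and let $U \subset Z$ be an open set of full measure on which $\Theta$ is continuous. Given $\eps > 0$, choose a compact set $K \subset U$ with $m_Z(K) \geq 1-\eps$. Cover $K$ by open sets $U_1,\ldots,U_s \subset U$, on each of which every coordinate of $\Theta$ oscillates by at most $2^{-D-1}$. Choose continuous functions $F_a \geq 0$, supported in $U_a$, whose sum is at most $1$ everywhere and equals $1$ on $K$. With $F_0 = 1 - \sum_{a \geq 1} F_a$, all the requirements hold.
\end{proof}

\section{Proof of Theorem \ref{Thm_Window}}
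\label{sec:window}

Fix $(X,\mu)$, $G$, $D$ and a F\o lner sequence $(\Phi_N)$. A \emph{regular family} is a compact and translation invariant set $\cW \subset [0,1]^{\bZ^d}$ such that the averages over $\Phi_N$ of every finite product of its members converge. If $\cW$ is a regular family, then so is $\cW^2 = \{ww' : w,w' \in \cW\}$.

A \emph{datum of type $(\cW,I)$} consists of a weight $w \in \cW$, a set $E$ outside which $w$ vanishes, a system $(g_i)_{i \in I}$ of shape $I$ on $E$, and functions $f_i$ with $\|f_i\|_\infty \leq 1$. To a datum we attach
\[
A_N = \Av_{n \in \Phi_N} w(n) \prod_{i \in I} g_i(n) f_i \qquad \textrm{and} \qquad \delta(N,N') = \|A_N - A_{N'}\|_2.
\]
We view $\delta$ as a point of the compact metrizable space $[0,2]^{\bN \times \bN}$. Let $\cK(\cW,I)$ be the \emph{closure} of the set of all $\delta$ which come from data of type $(\cW,I)$.

\begin{proposition}
\label{Prop_Cauchy}
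For every regular family $\cW$, every shape $I$ and every $\delta \in \cK(\cW,I)$, we have $\delta(N,N') \to 0$ as $N,N' \to \infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm_Window} assuming Proposition \ref{Prop_Cauchy}]
Normalize so that $\|f_i\|_\infty \leq 1$, and choose $D$ with $g_1,\ldots,g_\ell \in \cP_1(E)$. Adding $g_0 = 1$ and $f_0 = 1$, we obtain a datum of type $(\Omega_w,I_\ell)$. Its averages form a Cauchy sequence by the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_Cauchy}}

We argue by induction on $c(I)$, for all regular families at once. Write $\delta = \lim_\nu \delta^\nu$, where $\delta^\nu$ comes from a datum $(w^\nu,E^\nu,(g_i^\nu),(f_i^\nu))$ of type $(\cW,I)$.

If $I = \{o\}$, pass to a subsequence along which $w^\nu$ converges pointwise to some $w \in \cW$. Then
\[
\delta(N,N') \leq \Big| \Av_{n \in \Phi_N} w(n) - \Av_{n \in \Phi_{N'}} w(n) \Big| \to 0.
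\]
From now on, let $I \neq \{o\}$ and $j = \max I$, and assume that the proposition holds for $\cK' = \cK(\cW^2,I')$.

\subsubsection*{Step 1: Dual elements}

Define operators on $L^2(\mu)$ by
\[
B_N^\nu f = \Av_{n \in \Phi_N} w^\nu(n) \cdot g_j^\nu(n) f \cdot \prod_{i \neq j} g_i^\nu(n) f_i^\nu .
\]
These operators and their adjoints are contractions of both $L^2(\mu)$ and $L^\infty(\mu)$. Fix a non-principal ultrafilter $\cU$ on $\bN$. Let $\cH$ be the Hilbert space of bounded sequences $(f^\nu)$ in $L^2(\mu)$, with the inner product $\lim_{\cU} \langle f^\nu,h^\nu \rangle$, modulo sequences of norm zero. For each $N$, the operators $B_N^\nu$ induce a contraction $B_N$ of $\cH$, and
\[
\delta(N,N') = \| B_N f - B_{N'} f \|, \quad \textrm{where $f = (f_j^\nu)$}.
\]
A \emph{dual element} is an element $\xi = (\xi^\nu) \in \cH$ of the form
\[
\xi^\nu = (B^\nu_{M_\nu})^* h^\nu, \quad \textrm{where $\|h^\nu\|_\infty \leq 1$ and $\lim_{\cU} M_\nu = \infty$}.
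\]

\subsubsection*{Step 2: If $\xi$ is a dual element, then $(B_N \xi)$ is a Cauchy sequence}

Put $h_o^\nu = h^\nu \overline{f_o^\nu}$, and $h_i^\nu = \overline{f_i^\nu}$ for $i \neq o,j$. Since $g_o^\nu = 1$, we have
\[
\xi^\nu = \Av_{m \in \Phi_{M_\nu}} w^\nu(m) \prod_{i \neq j} g_j^\nu(m)^{-1} g_i^\nu(m) h_i^\nu .
\]
For fixed $n$, replacing $m$ with $n+m$ in the summand changes this average by at most $|\Phi_{M_\nu} \triangle (\Phi_{M_\nu}+n)|/|\Phi_{M_\nu}|$ in the supremum norm. This quantity tends to zero along $\cU$. Fix $N$, and make this replacement in the $n$-th term of $B_N^\nu \xi^\nu$, for each $n \in \Phi_N$. We obtain
\[
\lim_{\cU} \Big\| B_N^\nu \xi^\nu - \Av_{m \in \Phi_{M_\nu}} A_N^{\nu,m} \Big\|_\infty = 0,
\]
where, in the notation of Lemma \ref{Lemma_reduction},
\[
A_N^{\nu,m} = \Av_{n \in \Phi_N} w^\nu(n) w^\nu(n+m) \prod_{i \neq j} \Big( g_i^\nu(n) f_i^\nu \cdot (g_i^\nu)^{(m)}(n) h_i^\nu \Big).
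\]
The weight $w^\nu \cdot w^\nu(\cdot+m)$ belongs to $\cW^2$ and vanishes outside $E^\nu_m$. When $i' = i$, the two factors in the bracket combine to $g_i^\nu(n)(f_i^\nu h_i^\nu)$. By Lemma \ref{Lemma_reduction}, the $A_N^{\nu,m}$ are therefore the averages of a datum of type $(\cW^2,I')$. Let $\delta^{\nu,m} \in \cK'$ be the corresponding point.

Let $\pi_\nu$ be the distribution of $\delta^{\nu,m}$ when $m$ is uniform in $\Phi_{M_\nu}$. Since $\cK'$ is compact, the $\pi_\nu$ have a weak* limit $\pi$ along $\cU$, which is a probability measure on $\cK'$. Evaluation at $(N,N')$ is continuous on $\cK'$, so
\[
\| B_N \xi - B_{N'} \xi \| \leq \lim_{\cU} \Av_{m \in \Phi_{M_\nu}} \delta^{\nu,m}(N,N') = \int_{\cK'} \delta'(N,N') \, d\pi(\delta').
\]
By the induction hypothesis and dominated convergence, the right-hand side tends to zero as $N,N' \to \infty$.

\subsubsection*{Step 3: The remainder}

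Let $\cH_o$ be the closed linear span of the dual elements, and let $\eps > 0$. Choose a finite linear combination $\zeta$ of dual elements such that the orthogonal projection of $\eta = f - \zeta$ onto $\cH_o$ has norm at most $\eps$. The element $\eta$ has a representative $(\eta^\nu)$ which is bounded in $L^\infty(\mu)$. We claim that
\begin{equation}
\label{eq_remainder}
\varlimsup_{N \to \infty} \|B_N \eta\| \leq \eps.
\end{equation}

Otherwise there are $\eps' > \eps$ and $N_1 < N_2 < \cdots$ such that every set
\[
U_k = \{ \nu : \|B^\nu_{N_k} \eta^\nu\|_2 > \eps' \}
\]
belongs to $\cU$. For $\nu \in U_1$, let $M_\nu = N_k$, where $k \leq \nu$ is maximal with $\nu \in U_k$. For other $\nu$, let $M_\nu = 1$. Then $\lim_{\cU} M_\nu = \infty$. The sequence $h^\nu = B^\nu_{M_\nu} \eta^\nu$ is bounded in $L^\infty(\mu)$, and it defines $h \in \cH$ with $\|h\| \geq \eps'$. The element $\xi = ((B^\nu_{M_\nu})^* h^\nu)$ is a multiple of a dual element, and $\|\xi\| \leq \|h\|$. Hence
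\[
\|h\|^2 = \langle \eta, \xi \rangle \leq \eps \|\xi\| \leq \eps \|h\|,
\]
which is a contradiction. This proves \eqref{eq_remainder}.

By Step 2, $(B_N \zeta)$ is a Cauchy sequence. It follows that $\varlimsup_{N,N' \to \infty} \delta(N,N') \leq 2\eps$. Since $\eps$ is arbitrary, the induction is complete. \qed

\section{Proof of Theorem \ref{Thm_Main}}
\label{sec:main}

Assume that $\|f_i\|_\infty \leq 1$, and put $V(n) = \prod_{i=1}^\ell g_i(n) f_i$. Apply Theorem \ref{Thm_Decomp} to all the exponents which occur in $g_1,\ldots,g_\ell$. Given $\eps > 0$, let $F_0,\ldots,F_s$ be the resulting functions and put $w_a(n) = F_a(\tau(n)z_o)$. Then
\begin{equation}
\label{eq_split}
V = w_0 V + \sum_{a=1}^s w_a V.
\end{equation}
For $a \geq 1$, the weight $w_a$ is regular by Lemma \ref{Lemma_regular}, and the maps $g_i$ are locally polynomial on $\{w_a \neq 0\}$. By Theorem \ref{Thm_Window}, the averages of $w_a V$ converge in $L^2(\mu)$. By (N1),
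\[
\varlimsup_{N \to \infty} \Big\| \Av_{n \in \Phi_N} w_0(n) V(n) \Big\|_2 \leq \int F_0 \, dm_Z \leq \eps.
\]
As $\eps$ is arbitrary, the averages of $V$ form a Cauchy sequence. Two F\o lner sequences can be interleaved to form a third, so the limit is the same for all of them. \qed

\section{Proof of Theorem \ref{Thm_Primes}}
\label{sec:primes}

We now take $d = 1$. Following \cite{FHK}, we compare averages over the primes with averages over arithmetic progressions, and we do so one window at a time. For a bounded sequence $V$, write $P_N(V)$ for the average of $V(p)$ over the primes $p \leq N$. The letter $W$ denotes the product of the primes below some threshold, and $W \to \infty$ means that the threshold tends to infinity. The letter $b$ ranges over the integers in $[1,W]$ which are coprime to $W$.

\begin{proposition}
\label{Prop_Primes}
Let $w : \bZ \to [0,1]$ be a nilsequence, let $\ell \geq 0$, and let $g_1,\ldots,g_\ell$ be locally polynomial on $\{w \neq 0\}$. Put $V(n) = w(n) \prod_{i=1}^\ell g_i(n) f_i$, where $\|f_i\|_\infty \leq 1$. Then the limits
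\[
M_W(V) = \lim_{N \to \infty} \Av_b \Av_{1 \leq n \leq N} V(Wn+b) \quad \textrm{and} \quad \lim_{N \to \infty} P_N(V) = \lim_{W \to \infty} M_W(V)
\]
exist in $L^1(\mu)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm_Primes} assuming Proposition \ref{Prop_Primes}]
We use the decomposition \eqref{eq_split}. By the proposition, $P_N(w_a V)$ converges in $L^1(\mu)$ for $a \geq 1$. Let $q$ be the number of connected components of $Z$. It does not depend on $\eps$. By (N1) and (N2), the mean of $w_0$ along any progression of step $qW$ is the average of $F_0$ over one component, which is at most $q\eps$. Hence $M_W(w_0) \leq q\eps$ for all $W$. The proposition with $\ell = 0$ now gives
\[
\varlimsup_{N \to \infty} \|P_N(w_0 V)\|_1 \leq \lim_{N \to \infty} P_N(w_0) \leq q\eps.
\]
Thus $(P_N(V))$ is a Cauchy sequence in $L^1(\mu)$. It is bounded in $L^\infty(\mu)$, so it converges in $L^2(\mu)$.
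\end{proof}

\subsection{Gowers norms}

For $a : \bZ \to \bC$, put $\partial_m a(n) = a(n) \overline{a(n+m)}$ and $a_N = a \cdot 1_{[1,N]}$. For $s \geq 1$, the Gowers seminorm $\|a\|_{s,N}$ is defined by
\[
\|a\|_{s,N}^{2^s} = \frac{1}{N^{s+1}} \sum_{n,m_1,\ldots,m_s \in \bZ} \partial_{m_1} \cdots \partial_{m_s} a_N(n).
\]
It satisfies $\|a\|_{1,N} = |\frac1N \sum_n a_N(n)|$ and $\|1\|_{s,N} \leq 1$. Also, $\|a\|_{s,N} \leq \|a'\|_{s,N}$ if $|a| \leq a'$. The definition and H\"older's inequality give, for $s,t \geq 1$,
\begin{equation}
\label{eq_holder}
\frac{1}{N^s} \sum_{|m_1|,\ldots,|m_s| < N} \| \partial_{m_1} \cdots \partial_{m_s} a_N \|_{t,N} \leq 2^s \|a\|_{s+t,N}^{2^s}.
\end{equation}

Let $\Lambda'(n) = \log n$ if $n$ is prime, and $\Lambda'(n) = 0$ otherwise. With $\varphi$ denoting Euler's function, put
\[
a_{W,b}(n) = \frac{\varphi(W)}{W} \Lambda'(Wn+b) - 1.
\]
We use two known results. The first is due to Green, Tao and Ziegler \cite{GT1,GT2,GTZ}. It is stated in this form, with an equivalent normalization, in \cite[Theorem 2.2]{FHK}. The second is \cite[Proposition 2.4]{Fr1}.

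\begin{itemize}
\item[(P1)] For every $s \geq 1$, we have $\lim_{W \to \infty} \varlimsup_{N \to \infty} \max_b \|a_{W,b}\|_{s,N} = 0$.
\item[(P2)] For every nilsequence $w$ on $\bZ$ and every $\eps > 0$, there are an invertible measure-preserving transformation $S$ of a probability space $(Y,\rho)$, bounded functions $h_1,\ldots,h_k$ and integers $c_1,\ldots,c_k$ such that
\[
w'(n) = \int_Y \prod_{i=1}^k S^{c_i n} h_i \, d\rho
\]
satisfies $|w(n) - w'(n)| \leq \eps$ for all $n \geq 1$.
\end{itemize}

\begin{lemma}
\label{Lemma_CS}
Let $(g_i)_{i \in I}$ be a system of shape $I$ on $E \subset \bZ$, and let $\|f_i\|_\infty \leq 1$. If $a$ vanishes outside $E \cap [1,N]$, then
\[
\Big| \frac1N \sum_n a(n) \int_X \prod_{i \in I} g_i(n) f_i \, d\mu \Big| \leq 2 \|a\|_{c(I)+1,N}.
\]
\end{lemma}

\begin{proof}
This is clear for $I = \{o\}$, and we proceed by induction on $c = c(I)$. Let $j = \max I$, and let $Q$ denote the left-hand side. Apply $g_j(n)^{-1}$ inside the $n$-th integral, and remove $f_j$ by the Cauchy-Schwarz inequality. This gives
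\[
Q^2 \leq \Big\| \frac1N \sum_n a(n) \prod_{i \neq j} g_j(n)^{-1} g_i(n) f_i \Big\|_2^2 .
\]
Expand the square as a sum over pairs $(n,n+m)$, and apply $g_j(n)$ inside each integral. We get
\[
Q^2 \leq \frac1N \sum_{|m| < N} \Big| \frac1N \sum_n \partial_m a(n) \int_X \prod_{i \neq j} \Big( g_i(n) f_i \cdot g_i^{(m)}(n) \overline{f_i} \Big) \, d\mu \Big|.
\]
The function $\partial_m a$ vanishes outside $E_m \cap [1,N]$. By Lemma \ref{Lemma_reduction} and the induction hypothesis, the $m$-th term is at most $2\|\partial_m a\|_{c,N}$. Now \eqref{eq_holder} gives $Q^2 \leq 4 \|a\|_{c+1,N}^2$.
\end{proof}

\begin{lemma}
\label{Lemma_twist}
For every nilsequence $w$ on $\bZ$ and every $s \geq 1$,
\[
\lim_{W \to \infty} \varlimsup_{N \to \infty} \max_b \| a_{W,b} \cdot w(W \cdot + \, b) \|_{s,N} = 0.
\]
\end{lemma}

\begin{proof}
Let $\eps > 0$ and take $w'$ as in (P2). Write $a = a_{W,b}$, $v(n) = w(Wn+b)$ and $v'(n) = w'(Wn+b)$. Since $a \geq -1$, we have $|a| \leq a+2$, and so
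\begin{equation}
\label{eq_twist1}
\|a(v-v')\|_{s,N} \leq \eps (\|a\|_{s,N} + 2).
\end{equation}

Let $\widetilde{S}$ be the diagonal transformation $S \times \cdots \times S$ of $Y^{2^s}$. For all $m_1,\ldots,m_s$, we can write
\[
\partial_{m_1} \cdots \partial_{m_s} v'(n) = \int \prod_{i=1}^k \widetilde{S}^{c_i W n} H_i \, d\rho^{\otimes 2^s},
\]
where $H_i$ is a tensor product of translates of $h_i$ and $\overline{h_i}$. In particular, $\|H_i\|_\infty \leq \|h_i\|_\infty^{2^s}$. Apply Lemma \ref{Lemma_CS} to the cyclic group generated by $\widetilde{S}$, with $E = \bZ$, $D=1$ and the shape $I_k$. It gives $t$ and $C$, depending only on $w'$ and $s$, such that
\[
\Big| \frac1N \sum_n \partial_{m_1} \cdots \partial_{m_s} (a_N v')(n) \Big| \leq C \| \partial_{m_1} \cdots \partial_{m_s} a_N \|_{t,N}.
\]
Summing over $m_1,\ldots,m_s$ and using \eqref{eq_holder}, we obtain
\begin{equation}
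\label{eq_twist2}
\|av'\|_{s,N}^{2^s} \leq 2^s C \|a\|_{s+t,N}^{2^s}.
\end{equation}
By \eqref{eq_twist1}, \eqref{eq_twist2} and (P1), the upper limit as $W \to \infty$ of the quantity in the lemma is at most $2\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_Primes}}

Let $E = \{w \neq 0\}$, and let $D \geq 1$ bound the degrees on $E$ of all exponents in $g_1,\ldots,g_\ell$. If $u$ has degree at most $D$ on $E$, then $u(W \cdot + \, b)$ has degree at most $D$ on $\{ n : Wn+b \in E\}$. Hence the maps $g_i(W \cdot + \, b)$, together with $g_0 = 1$, form a system on this set whose shape $I_\ell$ does not depend on $W$ or $b$. The weight $w(W \cdot + \, b)$ is a nilsequence. By Lemma \ref{Lemma_regular} and Theorem \ref{Thm_Window}, the limit $M_W(V)$ exists.

Fix $W$ and put $N' = \fl{N/W}$. By the prime number theorem,
\begin{align*}
P_N(V) &= \frac1N \sum_{n=1}^N \Lambda'(n) V(n) + o(1) \\
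&= \Av_b \Av_{1 \leq n \leq N'} (1 + a_{W,b}(n)) \, V(Wn+b) + o(1),
\end{align*}
where the errors tend to zero in the supremum norm as $N \to \infty$. To bound the $L^1$-norm of the part containing $a_{W,b}$, integrate it against a function $f_0$ with $\|f_0\|_\infty \leq 1$, and apply Lemma \ref{Lemma_CS}. With $s = c(I_\ell)+1$, this yields
\[
\varlimsup_{N \to \infty} \|P_N(V) - M_W(V)\|_1 \leq 2 \varlimsup_{N \to \infty} \max_b \|a_{W,b} \cdot w(W \cdot + \, b)\|_{s,N}.
\]
By Lemma \ref{Lemma_twist}, the right-hand side tends to zero as $W \to \infty$. Therefore $(P_N(V))$ is a Cauchy sequence in $L^1(\mu)$, and $M_W(V)$ converges to its limit. \qed

\end{document}
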